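# A Tight Integrality Gap for Uniform Sparsest Cut and the Average Distortion of Negative Type Metrics in $\ell_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every large $n$ there is an $n$-point negative type metric that requires distortion $\Omega(\sqrt{\log n})$ to embed into $\ell_1$, even if only the average distance has to be preserved. Consequently, the SDP relaxations with triangle inequalities of *uniform* Sparsest Cut and *uniform* Balanced Edge-Separator have integrality gap $\Omega(\sqrt{\log n})$. This matches the upper bound of Arora, Rao and Vazirani up to a constant factor. The best previous lower bound, due to OpenAI, was $\Omega(\sqrt{\log n}/(\log\log n)^3)$.

Our construction joins two lines of work. From Khot and Vishnoi, and from Devanur, Khot, Saket and Vishnoi, it takes a quotient of the hypercube and its Fourier analysis. From OpenAI it takes the use of many coordinate charts on one space. We place two nested layers of charts on the low-dimensional faces of the cube and then pass to the quotient.

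## 1 Introduction

### 1.1 Metric Embeddings and Sparse Cuts

An instance of Sparsest Cut assigns a weight and a demand to every pair of $n$ vertices. The goal is a cut that minimizes the ratio of the weight cut to the demand cut. In Balanced Edge-Separator one minimizes the weight among cuts that separate a constant fraction of the demand. The *uniform* versions, in which every demand is one, are the classical graph partitioning problems.

Since $\ell_1$ metrics are the non-negative combinations of cuts, any embedding of a relaxed solution into $\ell_1$ yields a rounding algorithm [AR, LLR]. The semidefinite program (SDP) of Goemans and Linial [Goe, Lin] optimizes over *negative type* metrics, which are the squared Euclidean distances that obey the triangle inequality. For general demands its integrality gap is the worst $\ell_1$ distortion of such a metric. For uniform demands it is governed by *average* distortion [Rab].

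Arora, Rao and Vazirani [ARV] proved that the uniform gap is $O(\sqrt{\log n})$. Khot and Vishnoi [KV] gave the first unbounded lower bound, $(\log\log n)^{1/6-o(1)}$, for non-uniform demands. The non-uniform gap has since been determined, but the order of the uniform gap has remained open.

### 1.2 Our Contribution

We show that the analysis of [ARV] is optimal.

**Theorem 1.1 (Integrality Gap for Uniform Demands).** *For all sufficiently large $n$, the SDP relaxations with triangle inequalities of uniform Sparsest Cut and of uniform Balanced Edge-Separator have integrality gap $\Omega(\sqrt{\log n})$ on $n$ vertices. In particular, the gap for uniform Sparsest Cut is $\Theta(\sqrt{\log n})$.*

**Theorem 1.2 (Average Distortion).** *For all sufficiently large $n$ there is an $n$-point negative type metric $(V,d)$ such that every $1$-Lipschitz map $F:V\to\ell_1$ satisfies*
$$\sum_{v,w\in V}\|F(v)-F(w)\|_1\le \frac{C}{\sqrt{\log n}}\sum_{v,w\in V}d(v,w),$$
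*where $C$ is an absolute constant.*

The instances have non-negative real weights, obtained by duality. We make no claim about stronger relaxations.

### 1.3 Related Works

For non-uniform demands, the bound of [KV] was raised to $\Omega(\log\log n)$ by Krauthgamer and Rabani [KR]. Work on the Heisenberg group [LN, CKN] then led to the bound $\Omega(\sqrt{\log n})$ of Naor and Young [NY], which Chang, Naor and Ren [CNR] showed to be tight. The Heisenberg examples have bounded average distortion [CKN], so they give nothing for uniform demands. Theorem 1.2 implies the $\Omega(\sqrt{\log n})$ gap of [NY] by a different method.

For uniform demands, Devanur, Khot, Saket and Vishnoi [DKSV] proved a gap of $\Omega(\log\log n)$. Kane and Meka [KM] proved $\exp(\Omega(\sqrt{\log\log n}))$, also for strengthened relaxations. The closest work to ours is the recent preprint of OpenAI [OAI], which proves $\Omega(\sqrt{\log n}/(\log\log n)^3)$ along a sequence of sizes.

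We borrow the following from [OAI]:

- charts defined by Gaussian frames, and Lemma 2.4;
- the representation of a gradient by sines;
- the extension of a feature map by auxiliary features of reciprocal amplitudes, of which Lemma 3.1 is an abstract form;
- the repair of triangle inequalities by exponential kernels;
- the comparison of smoothed gradients across charts, and the passage to uniform demands by copying points.

The quotient by cyclic shifts, realized by summing tensor powers over an orbit, is from [DKSV], which builds on [KV]. Lemma 5.4 is in the spirit of [KKL, Bou, KKO].

### 1.4 Difficulty in Proving a Tight Lower Bound

This subsection and the next are informal. The construction of [OAI] covers a Euclidean cube in $\mathbb R^m$ by many *charts*. A chart records, to high precision, the inner products of a point with polynomially many Gaussian vectors, and it carries an $\ell_1$ metric. Copies of one point in different charts are very close. A cut cannot be aligned with the axes of most charts at once, and this produces a gap of about $\sqrt m$.

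Four factors are lost. Two factors of $\log m$ come from sums over scales, and sharper estimates remove them. The other two, each $\sqrt{\log m}$, come from the construction itself.

**The size.** An $m$-dimensional cube at inverse polynomial precision has $\exp(\Theta(m\log m))$ points. A tight example can afford only $\exp(O(m))$.

**The redundancy.** A chart has far more than $m$ axes. Some of them have correlation $\sqrt{\log m}$ times the typical one with the normal of a given cut, and the cut can rely on those axes alone.

### 1.5 Overview of Our Lower Bound

**A skeleton of the cube.** We keep only the faces of dimension $h\approx m/\ln m$. At inverse polynomial precision their union has $\exp(O(m))$ points. Each face receives charts of two types, one Gaussian and one adapted to the coordinates of the cube.

**A second layer of charts.** We round in a chart so that only about $b=m^{1/4}$ coordinates move at any time. On each $b$-dimensional block of moving coordinates we place further charts, built from a Kashin frame with just $2b$ axes. These need exponentially fine precision, which is affordable in dimension $b$. They bound the *Euclidean* norm of the gradient of a cut along a block. A random block contains a representative sample of the axes, so the few well correlated ones no longer help.

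**The quotient.** A cut that depends on few coordinates of the cube is constant on most faces and escapes the charts. We exclude such cuts by identifying points that differ by a cyclic shift. For a shift-invariant function, the Gaussian charts bound the Fourier weight above degree $c\log m$. This threshold is the one that faces of relative dimension $1/\ln m$ can detect. Below it, hypercontractivity shows that the gradient is spread over nearly all coordinates, and the coordinate charts bound that part.

### 1.6 Organization of the Paper

Section 2 states the main theorem, derives Theorems 1.1 and 1.2 from it, and collects tools. Section 3 shows how to add a layer of charts. Section 4 constructs the metric, and Section 5 proves that it has no good embedding. Appendix A proves two lemmas on frames. Appendix B proves the triangle inequality for the quotient.

## 2 Preliminaries

Throughout, $m$ is a large integer, $c$ and $C$ are positive absolute constants that may change from line to line, and $|\cdot|$ is the Euclidean norm. A quantity is *negligible* if it is $m^{-\omega(1)}$. We fix
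$$h=\lfloor m/\ln m\rfloor,\qquad p=h/m,\qquad q=p/8,\qquad b=\lceil m^{1/4}\rceil,\qquad N=hm^{11},$$
$$\Lambda=m^{1/10},\qquad k_0=\lceil\ln^2m\rceil,\qquad \delta=m^{-30},\qquad \varepsilon=e^{-\sqrt m}.$$

### 2.1 Kernels and Negative Type Metrics

A *kernel* is a function $Q(x,y)=\|\Phi(x)-\Phi(y)\|^2$, where the *feature map* $\Phi$ takes values in a real Hilbert space. Its *defect* is
$$\operatorname{def}Q(x,y,z)=Q(x,z)-Q(x,y)-Q(y,z)=2\langle\Phi(x)-\Phi(y),\Phi(y)-\Phi(z)\rangle .$$
A *negative type metric* is a kernel whose defect is never positive. Until Section 4.4 we allow distinct points to be at distance zero.

Sums of kernels are kernels, and $\ell_1$ distances are kernels. If $Q$ is a kernel and $\lambda>0$, then $e^{-\lambda Q}$ is positive semidefinite, and $1-e^{-\lambda Q}$, $\ln(1+\lambda Q)$ and $Q^\alpha$ for $0<\alpha\le1$ are kernels [Sch, DL].

For $\theta>0$ and $a,a'\in[0,\infty]$ put
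$$\Delta_\theta(a,a')=\frac{\min(a,\theta)\min(a',\theta)}{\theta},\qquad R_\theta(r)=\int_0^\theta\big(1-e^{-r^2/s^2}\big)\,ds .$$
We have $R_\theta'(r)=2\int_{r/\theta}^\infty e^{-s^2}ds$, and so $R_\theta''(r)=-\frac2\theta e^{-r^2/\theta^2}$. Integrating twice gives
$$2e^{-4}\Delta_\theta(a,a')\le R_\theta(a)+R_\theta(a')-R_\theta(a+a')\le2\Delta_\theta(a,a').\tag{1}$$

### 2.2 The Cut Problems and their SDP Relaxations

Let $\mathrm{wt}(v,w)\ge0$ be weights on the pairs of an $n$-point set $V$. Let $\mathrm{cut}_S(v,w)$ indicate that $S$ separates $v$ from $w$, and let $\operatorname{avg}$ denote the average over pairs.

Up to normalization, uniform Sparsest Cut minimizes $\sum\mathrm{wt}\cdot\mathrm{cut}_S/\operatorname{avg}\mathrm{cut}_S$ over non-trivial $S$. Its SDP relaxation minimizes $\sum\mathrm{wt}\cdot d/\operatorname{avg}d$ over negative type metrics $d$.

For Balanced Edge-Separator we use the definition of [KV], with the balance parameter equal to a third of the total demand. The SDP minimizes $\sum\mathrm{wt}\cdot d$ over negative type metrics $d(v,w)=\frac14\|\mathbf v-\mathbf w\|^2$ given by unit vectors, subject to $\operatorname{avg}d\ge\frac13$. Its value is compared with the least weight of a cut with $\operatorname{avg}\mathrm{cut}_S\ge\frac19$.

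### 2.3 Our Integrality Gap Instance

**Theorem 2.1 (Main Theorem).** *For every large $m$ and every $n\ge e^{Cm}$ there is an $n$-point negative type metric $(V,d_V)$ with the following properties.*

1. *Its diameter is at most $C$.*
2. *All but an $o(1)$ fraction of the pairs have $d_V\ge c$.*
3. *If a random function $f:V\to\{0,1\}$ satisfies $\mathbb E|f(v)-f(w)|\le d_V(v,w)$ for all $v,w$, then $\operatorname{avg}\mathbb E|f(v)-f(w)|\le C/\sqrt m$.*

**Proof of Theorems 1.1 and 1.2.** Take $m=\lfloor c\ln n\rfloor$. Let $F:V\to\ell_1$ be $1$-Lipschitz, and write $\|F(v)-F(w)\|_1=\sum_S\lambda_S\mathrm{cut}_S(v,w)$ with $\lambda_S\ge0$. Take an independent Poisson$(\lambda_S)$ number of copies of each indicator $1_S$, and let $f$ be their sum modulo $2$. (A random XOR of cuts is also used in [KV].) Then
$$\mathbb E|f(v)-f(w)|=\tfrac12\big(1-e^{-2\|F(v)-F(w)\|_1}\big).$$
By Property 1, this lies between $c\|F(v)-F(w)\|_1$ and $d_V(v,w)$. Properties 2 and 3 now give Theorem 1.2.

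We have shown that the linear program
$$\max\Big\{\sum_S\lambda_S\operatorname{avg}\mathrm{cut}_S\ :\ \lambda\ge0,\ \sum_S\lambda_S\mathrm{cut}_S\le d_V\Big\}$$
has value at most $C/\sqrt m$. Its dual provides weights $\mathrm{wt}\ge0$ with
$$\sum\mathrm{wt}\cdot d_V\le C/\sqrt m,\qquad \sum\mathrm{wt}\cdot\mathrm{cut}_S\ge\operatorname{avg}\mathrm{cut}_S\quad\text{for all }S.$$
Since $\operatorname{avg}d_V\ge c$, this is the gap for Sparsest Cut.

For Balanced Edge-Separator take unit vectors with $\langle\mathbf v,\mathbf w\rangle=e^{-\lambda d_V(v,w)}$. Then $d=\frac12(1-e^{-\lambda d_V})$ is a metric. By Property 2, $\operatorname{avg}d\ge\frac13$ when $\lambda$ is a large constant. The SDP value is $O(1/\sqrt m)$, while every admissible cut has weight at least $\frac19$. ∎

### 2.4 Analytic Tools

**Fourier analysis.** We follow [O'D]. For $\varphi:\{-1,1\}^m\to\mathbb R$, let $\mathrm D\varphi$ be the vector with entries $\mathrm D_i\varphi(y)=\frac12(\varphi(y^{i\to1})-\varphi(y^{i\to-1}))$. Let $T_\rho$ be the noise operator, and let $W^{>k}(\varphi)$ be the Fourier weight above degree $k$. Bonami's lemma states that $\mathbb E\varphi^4\le9^k(\mathbb E\varphi^2)^2$ if $\varphi$ has degree at most $k$.

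**Fact 2.2 (Smoothing).** Fix a smooth probability density $\chi$ supported in $[-1,1]$ with $\int|\chi'|\le3$. For a function $f$ on $\mathbb R^k$ let $\mathcal M_\eta f(x)=\int f(x+\eta\zeta)\prod_i\chi(\zeta_i)\,d\zeta$. If $f$ is Lipschitz, then $\nabla\mathcal M_\eta f=\mathcal M_\eta\nabla f$. If random bounded functions $f,f'$ satisfy $\mathbb E|f-f'|\le\theta$ at every point of $x+[-\eta,\eta]^k$, then
$$\mathbb E\|\nabla\mathcal M_\eta f(x)-\nabla\mathcal M_\eta f'(x)\|_1\le3k\theta/\eta .$$
In particular, $\|\nabla\mathcal M_\eta f\|_1\le3k/\eta$ when $0\le f\le1$. Both bounds follow by differentiating $\chi$.

**Fact 2.3 (Sampling).** Let $Z_i\in[0,1]$ be $k_0$-wise independent, with $\sum\mathbb EZ_i\le a$ and $a\ge k_0$. Then $\Pr[\sum Z_i>4a]\le2^{-k_0}$, which is negligible.

Indeed, $\mathbb E(\sum Z_i)^{k_0}\le(a+k_0)^{k_0}$, because in the expansion each index either repeats an earlier one or contributes an independent factor.

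The next two lemmas are proved in Appendix A.

**Lemma 2.4 (Gaussian Frames).** *There are vectors $g_{t,j}\in\mathbb R^m$, for $t\le m^2$ and $j\le N$, with the following properties.*

- **(F1)** *For every $t$, $|g_{t,j}|\le2\sqrt m$ for all $j$, and $\frac1N\sum_j\langle g_{t,j},w\rangle^2\le2|w|^2$ for all $w$.*
- **(F2)** *For every $t$ and all $|a|\le e^m$, $\big|\frac1N\sum_jg_{t,j}\sin\langle g_{t,j},a\rangle-ae^{-|a|^2/2}\big|\le m^{-3}$.*
- **(F3)** *For every $w$, at least half of the indices $t$ satisfy $\max_j|\langle g_{t,j},w\rangle|\le\Lambda|w|$.*

Pairing (F2) with a unit vector $a$ shows that
$$\frac1N\sum_j|\langle g_{t,j},w\rangle|\ge\frac{|w|}2\quad\text{for all }w.\tag{2}$$

Kashin's theorem [Kas] provides a $2b\times b$ matrix $U$ with orthonormal columns such that $\|Uw\|_1\ge c\sqrt b\,|w|$ for all $w$. By duality, every $a\in\mathbb R^b$ equals $U^{\mathsf T}\kappa$ for some $\kappa$ with $\|\kappa\|_\infty\le C|a|/\sqrt b$. Define the norm
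$$\|a\|_U=\min\{\|\kappa\|_1:U^{\mathsf T}\kappa=a\}.$$
Taking $\kappa=Ua$ shows that $\|a\|_U\le\sqrt{2b}\,|a|$.

**Lemma 2.5 (Rotated Kashin Frames).** *There is a set $\mathcal O$ of $e^{O(b^2)}$ orthogonal $b\times b$ matrices, with a probability distribution on it, such that $\mathbb E_{O}\|Oa\|_U\ge c\sqrt b\,|a|$ for all $a$.*

## 3 Adding a Layer of Charts

This section has two lemmas, each of which is used twice. The first extends a kernel to a thin neighborhood in a space of higher dimension. The second repairs the triangle inequality.

### 3.1 Thickening

Let $Y$ be a disjoint union of finitely many bounded open convex sets $P\subset\mathbb R^k$, called *patches*. Each patch has an injective $K\times k$ matrix $G_P$, its *frame*, with pseudoinverse $G_P^+=(G_P^{\mathsf T}G_P)^{-1}G_P^{\mathsf T}$. Put $\rho(x,y)=\|G_P(x-y)\|_1$ if $x$ and $y$ lie in the same patch $P$, and $\rho(x,y)=\infty$ otherwise.

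The *$\alpha$-thickening* $\widehat Y$ is the disjoint union of the convex sets
$$\widehat P=\{G_Px+\nu\ :\ x\in P,\ G_P^{\mathsf T}\nu=0,\ |\nu|<\alpha\}\subset\mathbb R^K.$$
For $u=G_Px+\nu$ we write $\bar u=x$. Put $\widehat\rho(u,v)=\|u-v\|_1$ within one $\widehat P$, and $\widehat\rho=\infty$ otherwise.

**Lemma 3.1 (Thickening).** *Let $Q$ be a kernel on $Y$ with feature map $\Phi$, and let $\Theta\subset(0,1)$ have at most two elements. Let $M$ be an upper bound for $2$, $K$, $1/\min\Theta$ and all $\|G_P\|,\|G_P^+\|$. Assume the following.*

- **(T1)** *$\operatorname{def}Q(x,y,z)\le C\sum_{\theta\in\Theta}\Delta_\theta(\rho(x,y),\rho(y,z))$.*
- **(T2)** *There is $H:Y\times Y\to\mathbb R^K$ with $H(x,x)=0$ and $\|H\|_\infty\le C$ such that, for $x\in P$,*
$$\big\|(G_P^+)^{\mathsf T}\big(\nabla_xQ(x,y)-G_P^{\mathsf T}H(x,y)\big)\big\|_\infty\le C.$$
- **(T3)** *$H_i(x,y)=\langle A_i(x),\Psi(y)\rangle$ for Hilbert space valued maps $A_i,\Psi$ on $Y$. The maps $\Phi,\Psi,A_i$ are $C^1$, and they and their first derivatives are bounded by $M$.*

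*Then there are $\alpha,\theta'\ge M^{-O(1)}$ with $\theta'\le\min\Theta$, and a kernel $\widehat Q$ on the $\alpha$-thickening, such that:*

- **(a)** *$|\widehat Q(u,v)-Q(\bar u,\bar v)|\le C\min\Theta$;*
- **(b)** *$\|\nabla_u\widehat Q(u,v)\|_\infty\le C$;*
- **(c)** *$\operatorname{def}\widehat Q(u,v,w)\le C\sum_{\theta\in\Theta\cup\{\theta'\}}\Delta_\theta(\widehat\rho(u,v),\widehat\rho(v,w))$.*

**Proof.** Let $\theta_0=\min\Theta$, and let $\lambda$ be a large fixed power of $M$. The feature map of $\widehat Q$ is
$$\widehat\Phi(G_Px+\nu)=\Phi(x)\oplus\Big(\lambda^{-1}\Psi(x)-\frac\lambda2\sum_i\nu_iA_i(x)\Big).\tag{3}$$
At $\nu=0$ this gives the kernel $Q^+(x,y)=Q(x,y)+\lambda^{-2}\|\Psi(x)-\Psi(y)\|^2$. We have
$$\|\Psi(x)-\Psi(y)\|\le2M^2\min(\rho(x,y),1)\le2M^3\min(\rho(x,y),\theta_0).$$
Hence $Q^+$ satisfies (T1) and $|Q^+-Q|\le\theta_0$.

For every $\alpha\le1$, the map $\widehat\Phi$ is $M'$-Lipschitz on each $\widehat P$, where $M'=M^{O(1)}$ does not depend on $\alpha$. Set $\theta'=\min(\theta_0,1/(2M'^2))$. Then take $\alpha=M^{-O(1)}$ so small that
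$$\alpha\le\lambda^{-4},\qquad 2\sqrt K\alpha\le\theta',\qquad |\widehat Q(u,v)-Q^+(\bar u,\bar v)|\le\theta'/3 .$$
This gives (a).

For (b), let $x=\bar u$ and $y=\bar v$, and move $u$ with velocity $\dot u=G_P\dot x+\dot\nu$, so that $\dot x=G_P^+\dot u$. By (3), the derivative of $\widehat Q(u,v)$ is
$$\langle\nabla_xQ(x,y),\dot x\rangle-\sum_i\dot\nu_i\langle A_i(x),\Psi(x)-\Psi(y)\rangle$$
up to an error of $M^{O(1)}(\lambda^{-2}+\lambda^2\alpha)|\dot u|$. The exponent of $M$ here does not depend on $\lambda$, so the error is at most $|\dot u|$. Since $H(x,x)=0$, the displayed expression equals
$$\langle H(x,y),\dot u\rangle+\langle\nabla_xQ(x,y)-G_P^{\mathsf T}H(x,y),\,G_P^+\dot u\rangle .$$
Now (T2) gives (b).

For (c), let $a=\widehat\rho(u,v)$ and $a'=\widehat\rho(v,w)$. By symmetry assume $a\le a'$.

**(Case 1) $a'\le\theta'$.** The defect is at most $2M'^2aa'\le\Delta_{\theta'}(a,a')$.

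**(Case 2) $a\le\theta'<a'$.** By (b), the defect is at most $\widehat Q(u,w)-\widehat Q(v,w)\le Ca=C\Delta_{\theta'}(a,a')$.

**(Case 3) $\theta'<a$.** The defect is at most $\operatorname{def}Q^+(\bar u,\bar v,\bar w)+\theta'$, and $\theta'=\Delta_{\theta'}(a,a')$. Moreover $\rho(\bar u,\bar v)\le a+2\sqrt K\alpha\le2a$, and likewise $\rho(\bar v,\bar w)\le2a'$. Apply (T1) for $Q^+$. ∎

### 3.2 Repairing the Triangle Inequality

The repair uses at most three scales, so it changes short distances by only a constant factor. We also need a smoothed version. For $\gamma>0$ define
$$|t|_\gamma=|t|-\frac{R_\gamma(|t|)}{\sqrt\pi}=\frac1{\sqrt\pi}\int_\gamma^\infty\big(1-e^{-t^2/s^2}\big)ds ,$$
and let $|t|_0=|t|$. The function $|t-t'|_\gamma$ is a kernel. For $\gamma>0$ the function $|\cdot|_\gamma$ is smooth, $1$-Lipschitz and increasing in $|t|$, and its $j$-th derivative is $O_j(\gamma^{1-j})$.

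Put $\rho_\gamma(u,v)=\sum_i|u_i-v_i|_\gamma$ within one $\widehat P$, and $\rho_\gamma=\infty$ otherwise. When $\widehat\rho$ is finite,
$$0\le\widehat\rho-\rho_\gamma\le\min(\widehat\rho,K\gamma).\tag{4}$$

**Lemma 3.2 (Repair).** *Let $\widehat Q$ be a kernel on $\widehat Y$ with $\operatorname{def}\widehat Q\le C_0\sum_{\theta\in\Theta'}\Delta_\theta(\widehat\rho,\widehat\rho)$ as in (c), where $|\Theta'|\le3$. For $0\le\gamma\le\min\Theta'/K$ let*
$$Q^{(\gamma)}=\widehat Q+3C_0\sum_{\theta\in\Theta'}\theta\big(1-e^{-\rho_\gamma/\theta}\big).$$
*Then $Q^{(\gamma)}$ is a kernel and $Q^{(0)}$ is a negative type metric. For $\gamma>0$,*
$$\operatorname{def}Q^{(\gamma)}(u,v,w)\le C\Delta_{K\gamma}\big(\widehat\rho(u,v),\widehat\rho(v,w)\big)+C\sum_{i}\Delta_\gamma\big(|u_i-v_i|,|v_i-w_i|\big),\tag{5}$$
*where the last sum is present only if $u,v,w$ lie in the same $\widehat P$.*

**Proof.** The matrix $e^{-\rho_\gamma/\theta}$ is block diagonal with positive semidefinite blocks, so $Q^{(\gamma)}$ is a kernel.

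Let $a,a'$ be as in the previous proof, and let $a_\gamma,a'_\gamma$ be the corresponding values of $\rho_\gamma$. Let $\Sigma$ be the last sum in (5), with $\Sigma=0$ if it is absent or if $\gamma=0$. By (1), $\rho_\gamma(u,w)\le a_\gamma+a_\gamma'+2\Sigma$.

The function $J(a)=\theta(1-e^{-a/\theta})$ is increasing and $1$-Lipschitz, and
$$J(a)+J(a')-J(a+a')=J(a)J(a')/\theta\ge\tfrac13\Delta_\theta(a,a').$$
So $J(\rho_\gamma)$ has defect at most $2\Sigma-\frac13\Delta_\theta(a_\gamma,a'_\gamma)$. For $\gamma=0$ these terms cancel the defect of $\widehat Q$. For $\gamma>0$, inequality (4) and $K\gamma\le\theta$ give
$$\Delta_\theta(a,a')-\Delta_\theta(a_\gamma,a_\gamma')\le2\Delta_{K\gamma}(a,a'),$$
which proves (5). ∎

## 4 The Integrality Gap Instance

### 4.1 The Base Kernel and the First Layer

A *face* $\Gamma$ is given by a set $S\subset[m]$ of size $h$ and a sign for each coordinate outside $S$. It consists of the points with those signs whose remaining coordinates lie in $(-3,3)$. We identify $\Gamma$ with $(-3,3)^S$. Let $\Omega$ be the union of all faces. The group $\mathbb Z_m$ acts on $\Omega$ by cyclic shifts $x\mapsto\sigma x$.

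With $r=r(x,y)=|x-y|/\sqrt m$, define the shift-invariant kernel
$$Q_0(x,y)=r^2+10^4\sqrt p\,\big(R_{\sqrt p}(r)-R_\delta(r)\big)\qquad(x,y\in\Omega).$$
It satisfies $r^2\le Q_0\le Cr$.

A *chart* is specified by a face $\Gamma$, an index $t\le m^2$, a type, and a shift $\sigma$. It is a copy of $\Gamma$ in which the point $x$ has *base point* $\pi(x)=\sigma x$. Its frame $G$ has $2N$ rows in $\mathbb R^S$ and does not depend on $\sigma$.

- In the *Gaussian* type, the first $N$ rows are $\frac1{N\sqrt m}\,g_{t,j}|_S$.
- In the *coordinate* type, the first $N$ rows are $\frac pNe_i$ for $i\in S$, each repeated $N/h$ times.
- In both types, the last $N$ rows are $\frac{\sqrt p}{N\sqrt m}\,g_{t,j}|_S$.

Every row has norm at most $2/N$. By (2),
$$\|G(x-y)\|_1\ge\tfrac12\sqrt p\,r(x,y),\qquad G^{\mathsf T}G\succeq\frac p{4Nm}I.\tag{6}$$

Call a Hilbert space valued map *tame* if it is $C^2$ and it and its first two derivatives are bounded by $m^{O(1)}$.

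**Lemma 4.1.** *On the disjoint union of the charts, the kernel $Q_0(\pi x,\pi y)$ satisfies (T1)–(T3) with $\Theta=\{\sqrt p\,\delta\}$ and $M=m^{O(1)}$. The maps $\Phi,\Psi,A_i$ can be taken tame.*

**Proof.** *(T1).* Let $x,y,z\in\Omega$, and put $a=r(x,y)$ and $a'=r(y,z)$. The defect of $r^2$ is $\frac2m\sum_i(x_i-y_i)(y_i-z_i)$. A term is non-positive when its three entries are signs. At most $3h$ terms remain, and in them each difference is less than $6$. By Cauchy–Schwarz, the defect of $r^2$ is at most $242\sqrt p\,\Delta_{\sqrt p}(a,a')$.

The function $R_{\sqrt p}-R_\delta$ is increasing. By (1), its contribution to the defect is at most
$$10^4\sqrt p\,\big(2\Delta_\delta(a,a')-2e^{-4}\Delta_{\sqrt p}(a,a')\big).$$
As $2\cdot10^4e^{-4}>242$, we get $\operatorname{def}Q_0\le C\Delta_{\sqrt p\delta}(\sqrt p\,a,\sqrt p\,a')$. Now use (6).

*(T2).* Let $x$ lie in a chart with shift $\sigma$. Replace the second point by $\sigma^{-1}$ of its base point, call the result $y$, and put $a=(x-y)/\sqrt m$. The first $N$ entries of $H$ represent the gradient $2(x-y)/m$ of $r^2$.

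In the coordinate type, the entry for a row $\frac pNe_i$ is $2(x_i-y_i)$, and the representation is exact. In the Gaussian type, we take
$$H_j=2e^{|x|^2/2m}\sin\frac{\langle g_{t,j},x\rangle}{\sqrt m}-2e^{|y|^2/2m}\sin\frac{\langle g_{t,j},y\rangle}{\sqrt m}.$$
By (F2), the error is $O(m^{-3})$.

For the last $N$ entries, define for a function $F$ on $\mathbb R^m$
$$\mathcal IF(a)=4\int_\delta^{\sqrt p}\frac{|a|^2}{s^2}F(a/s)\frac{ds}s+2F(a/\delta)-2F(a/\sqrt p).$$
If $|F(a')|\le e^{-|a'|^2/2}$ at all the arguments $a'$ that occur, then $|\mathcal IF(a)|\le8$. No logarithm is lost here, because of the factor $|a|^2/s^2$.

The gradient of $(R_{\sqrt p}-R_\delta)(|a|)$ is $2a\int_\delta^{\sqrt p}s^{-2}e^{-|a|^2/s^2}ds$. Integration by parts shows that it equals $\mathcal IF_0(a)$, where $F_0(a)=ae^{-|a|^2}$. Take
$$H_{N+j}=10^4\,\mathcal IF_j(a),\qquad F_j(a)=e^{-|a|^2/2}\sin\langle g_{t,j},a\rangle .$$
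By (F2), $|\frac1N\sum_jg_{t,j}F_j(a')-F_0(a')|\le m^{-3}e^{-|a'|^2/2}$ at all arguments that occur.

Thus $H$ is bounded, it vanishes on the diagonal, and $|\nabla_xQ_0-G^{\mathsf T}H|\le Cm^{-3}$. By (6) and the bound on the rows, $(G^+)^{\mathsf T}$ has norm at most $8m/p$ from $\ell_2$ to $\ell_\infty$. This proves (T2).

*(T3).* The Gaussian kernel $e^{-|a|^2/2s^2}$ has the feature map $x\mapsto(\cos,\sin)\big(\langle g,x\rangle/(s\sqrt m)\big)$ in $L_2$ of a standard Gaussian $g$. This map is tame for $s\ge\delta/2$. Hence $Q_0$ has a tame feature map.

Consider the functions of the form $\langle A(x),\Psi(y)\rangle$ with $A,\Psi$ tame. They include these Gaussian kernels, $|a|^2$, $\sin(\langle g_{t,j},a\rangle/s)$, and tame scalar functions of one argument. The class is closed under bounded products, by tensoring. It is also closed under sums and integrals of polynomial total mass, by direct sums. So it contains every entry of $H$.

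As formulas in $x$ and the base point of $y$, these entries do not depend on the face. They form a list of $m^{O(1)}$ functions. The direct sum of their maps $\Psi$ serves for all charts. ∎

Apply Lemma 3.1. We obtain a kernel $\widehat Q_0$ on thickened charts in $\mathbb R^{2N}$, with $\alpha,\theta'\ge m^{-O(1)}$. By (3), its feature map is tame. A point $u$ of a thickened chart has base point $\pi(\bar u)$.

### 4.2 Blocks and the Second Layer

Let $L$ be the power of two with $24N/b\le L<48N/b$. Let $\Xi\subset\{0,\dots,L-1\}^{2N}$ be a multiset of size $m^{O(k_0)}$ such that a uniformly random $\xi\in\Xi$ has uniform, $k_0$-wise independent coordinates. Polynomials of degree less than $k_0$ over a field of characteristic two give such a multiset.

Let $\tau>0$ be a mesh, to be fixed shortly. For $\xi\in\Xi$ define $\psi_\xi:\mathbb R^{2N}\to\mathbb R^{2N}$ coordinatewise. If $u_i=\tau(j+s)$ with $j\in\mathbb Z$ and $s\in[0,1)$, then
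$$\psi_\xi(u)_i=\tau\big(j+\min\{1,\max\{0,Ls-\xi_i\}\}\big).$$
This is an $L$-Lipschitz staircase. It takes values in $\tau\mathbb Z$ except on one *ramp* of length $\tau/L$ in each period.

Let $B(u,\xi)$ be the set of $i$ such that $u_i$ is at distance less than $\tau/L$ from a ramp. Each $i$ belongs to it with probability at most $3/L$, and these events are $k_0$-wise independent. Let $z(u,\xi)$ be $\psi_\xi(u)$ rounded down to $\tau\mathbb Z^{2N}$. Then
$$\|u'-u\|_\infty<\tau/L\quad\Longrightarrow\quad\psi_\xi(u')\in z(u,\xi)+[-2\tau,2\tau]^{B(u,\xi)},\tag{7}$$
where a box indexed by a set of coordinates is zero outside that set.

The *blocks* of a chart with frame $G$ are the $b$-dimensional boxes
$$z(Gx,\xi)+(-3\tau,3\tau)^B,\qquad x\in[-2,2]^S,\quad \xi\in\Xi,\quad B\subset[2N],\ |B|=b.$$
Such a block lies within $\ell_\infty$ distance $4\tau$ of $Gx$. Fix $\tau=m^{-O(1)}$, with $\tau\le\theta'$, so small that each such block lies in the thickened chart and its points $u$ satisfy $|\bar u-x|\le\delta$. Put
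$$\eta_0=m^{-10},\qquad\eta_1=m^{-20},\qquad\eta_2=\tau/L,\qquad\eta_3=m^{-5}\eta_2,\qquad\gamma=\frac{\eta_3}{Nm}.$$

Let $Q_1$ be the kernel $Q^{(\gamma)}$ that Lemma 3.2 produces from $\widehat Q_0$. Then
$$\|\nabla_uQ_1\|_\infty\le C_1,\qquad|Q_1-Q_0\circ\pi|\le C\delta,\tag{8}$$
for a constant $C_1$. Also, $Q_1$ has a tame feature map $\Phi_1$. Indeed, within a chart $e^{-\rho_\gamma/\theta}$ is a smooth positive definite function of $u-v$, and its derivatives of any fixed order are $m^{O(1)}$. By Bochner's theorem it has a tame Fourier feature map. We use orthogonal copies of this map for different charts.

The patches of the second layer are the pairs consisting of a block and a matrix $O\in\mathcal O$. Such a patch is a copy of the block, with coordinates $u-z\in\mathbb R^B$ and frame $UO$.

**Lemma 4.2.** *On the disjoint union of these patches, $Q_1$ satisfies (T1)–(T3) with $\Theta=\{b\gamma,2N\gamma\}$ and $M=m^{O(b)}$.*

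**Proof.** Let $\rho$ refer to the second layer. Within a patch, Kashin's theorem gives $\rho(u,v)\ge c\sqrt b\,|u-v|\ge c\|u-v\|_1$. So the first term in (5) is at most $C\Delta_{2N\gamma}(\rho(u,v),\rho(v,w))$.

If both values of $\rho$ are infinite, the sum in (5) is at most $2N\gamma=\Delta_{2N\gamma}(\infty,\infty)$. Otherwise, say $\rho(u,v)<\infty$. Only the $b$ coordinates in $B$ then contribute. By Cauchy–Schwarz the sum is at most
$$\gamma^{-1}\min\big(|u-v|,\sqrt b\gamma\big)\min\big(|(v-w)_B|,\sqrt b\gamma\big)\le C\Delta_{b\gamma}\big(\rho(u,v),\rho(v,w)\big).$$
This proves (T1).

For each $s\in\{-1,1\}^B$ choose $\kappa(s)$ with $(UO)^{\mathsf T}\kappa(s)=s$, $\|\kappa(s)\|_\infty\le C$ and $\kappa(-s)=-\kappa(s)$. Let $a_i=\partial_{u_i}Q_1(u,v)/C_1\in[-1,1]$ for $i\in B$. Define $H$ by multilinear interpolation:
$$H(u,v)=C_1\sum_{s}\kappa(s)\prod_{i\in B}\frac{1+s_ia_i}2 .$$
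The products form a probability distribution on $s$ with mean $a$. Hence $H$ is bounded and $(UO)^{\mathsf T}H$ is exactly the gradient of $Q_1$ along the block. On the diagonal $a=0$, so $H=0$. This proves (T2).

Finally, $a_i=\frac2{C_1}\langle\partial_i\Phi_1(u),\Phi_1(u)-\Phi_1(v)\rangle$. So each factor $(1+s_ia_i)/2$ is the inner product of $1\oplus\Phi_1(v)$ with a function of $u$ whose $C^1$ norm is $m^{O(1)}$. Therefore (T3) holds with $\Psi=(1\oplus\Phi_1)^{\otimes b}$ and $M=m^{O(b)}$. ∎

Apply Lemma 3.1 again, and then Lemma 3.2 with smoothing parameter $0$. The result is a negative type metric on a space $X$. This space is a disjoint union of thickened patches in $\mathbb R^{2b}$, which we call *pieces*. Their thickness is at least $m^{-O(b)}$, which is much larger than $\sqrt{b}\,\varepsilon$.

A point $v\in X$ has a chart, a *position* $\bar v\in\mathbb R^{2N}$ in a block of that chart, and a base point $\pi(v)\in\Omega$. The group $\mathbb Z_m$ acts on $X$ by changing only the shift of the chart, and $\pi(\sigma v)=\sigma\pi(v)$. Let $d$ be the average of our metric over this action.

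**Theorem 4.3.** *The function $d$ is a shift-invariant negative type metric on $X$ with the following properties.*

1. *$|d(v,w)-Q_0(\pi v,\pi w)|\le C\delta$.*
2. *If $v,w$ have the same chart, then $d(v,w)\le C\|\bar v-\bar w\|_1+CN\gamma$.*
3. *If $v,w$ lie in the same piece, then $d(v,w)\le C\|v-w\|_1$.*
4. *There are $e^{O(m)}$ pieces.*

**Proof.** Before averaging, the metric differs from $Q_1(\bar v,\bar w)$ by at most $CN\gamma$. So Properties 1 and 2 follow from (8). Property 3 follows from Lemma 3.1(b) and the form of the repair. All three bounds are shift-invariant, so they survive averaging.

There are $e^{O(m)}$ charts. In one chart, $z(Gx,\xi)$ is determined by $\xi$ and the integers $\lfloor L(Gx)_i/\tau\rfloor$. These are determined by the signs of $m^{O(1)}$ affine functions of $x\in\mathbb R^h$. By the standard bound for hyperplane arrangements, they take $m^{O(h)}=e^{O(m)}$ values. The choices of $\xi$, $B$ and $O$ contribute a factor $e^{o(m)}$. ∎

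For each $x\in\Omega\cap[-2,2]^m$ we fix, measurably, a point $v(x)\in X$ with $|\pi(v(x))-x|\le\delta$.

### 4.3 The Quotient

Call $v\in X$ *good* if its base point $x$ satisfies $|\langle x,\sigma x\rangle|\le2m^{3/5}$ for all $\sigma\ne0$. This condition is shift-invariant. Put $d_*(v,w)=\min_\sigma d(\sigma v,w)$.

**Lemma 4.4 (Quotient).** *There is a negative type metric $\bar d$ on the good points with*
$$c\,d_*\le\bar d\le C\,d_*+Ce^{-m}.$$

The proof is in Appendix B.

### 4.4 The Finite Metric

Let $\mu$ be the law on $[-1,1]$ that is a uniform sign with probability $1-q$ and is uniform on $[-1,1]$ with probability $q$. Call $x\in[-1,1]^m$ *typical* if at most $h$ of its coordinates lie in $(-1,1)$ and $|\langle x,\sigma x\rangle|\le m^{3/5}$ for all $\sigma\ne0$. By Fact 2.3 and McDiarmid's inequality, $x\sim\mu^m$ is typical except with negligible probability. A point of $X$ whose base point is within distance $4$ of a typical point is good.

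The good points of one piece can be covered by $(Cb/\varepsilon)^{2b}=e^{o(m)}$ balls of $\ell_1$ radius $\varepsilon$ centered at good points. Let $V_0$ be the set of all these centers, so that $|V_0|=e^{O(m)}$. Assign each good point, measurably, to a center at $d$-distance at most $C\varepsilon$.

Let $\mu_0$ be the law of the center assigned to $v(x)$, where $x\sim\mu^m$ is conditioned on being typical. For $n\ge m|V_0|$, let $V$ be a multiset of size $n$ that contains each $v\in V_0$ at least $1+\lfloor(n-|V_0|)\mu_0(v)\rfloor$ times. Its uniform distribution is within $1/m$ of $\mu_0$ in total variation. For distinct elements of $V$ put $d_V=\bar d+\varepsilon$. This is a negative type metric of bounded diameter.

For independent $x,x'\sim\mu^m$, Hoeffding's inequality gives $\min_\sigma r(\sigma x,x')\ge1$ with probability $1-o(1)$. Theorem 4.3 and Lemma 4.4 then give $d_V\ge c$ for all but an $o(1)$ fraction of pairs. This proves Properties 1 and 2 of Theorem 2.1.

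## 5 Soundness: No Good Embedding

Let $f$ be a random function as in Property 3 of Theorem 2.1. Give each good point of $X$ the value of $f$ at a fixed copy of its center, and give all other points the value $0$. For good $v,w$,
$$\mathbb E|f(v)-f(w)|\le C\,d_*(v,w)+C\varepsilon.\tag{9}$$
For $x\in\Omega\cap[-2,2]^m$ define
$$\widehat f(x)=\frac1m\sum_\sigma f(v(\sigma x)),$$
and put $\widehat f=0$ elsewhere. This function is shift-invariant and takes values in $[0,1]$. If $v(x)$, the points $v(\sigma x)$ and $w$ are good, then (9) and Theorem 4.3(1) give
$$\mathbb E|\widehat f(x)-f(w)|\le C|x-\pi(w)|/\sqrt m+C\delta.\tag{10}$$

We will prove that
$$\mathbb E\operatorname{Var}_{\mu^m}(\widehat f)\le C/\sqrt m.\tag{11}$$
We first bound gradients on blocks, then on faces, and then pass to the hypercube.

### 5.1 Gradients on Blocks

Fix a chart $\mathcal C$ with shift $0$. For $u$ in the union of its blocks, let $f_{\mathcal C}(u)$ be the value of $f$ at a fixed point with chart $\mathcal C$ and position $u$. Put $f_{\mathcal C}=0$ elsewhere. For a block $\beta=z+(-3\tau,3\tau)^B$, let $f_\beta=\mathcal M_{\eta_3}(f_{\mathcal C}|_\beta)$, smoothed in the $b$ coordinates of $\beta$.

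**Lemma 5.1.** *Suppose that all points with chart $\mathcal C$ and position in $\beta$ are good. Then for $u\in z+[-2\tau,2\tau]^B$,*
$$\mathbb E|f_\beta(u)-f_{\mathcal C}(u)|\le Cb\eta_3,\qquad\mathbb E|\nabla f_\beta(u)|\le C\sqrt b .$$

**Proof.** The first bound follows from (9) and Theorem 4.3(2).

Fix $O\in\mathcal O$, and smooth $f$ at scale $\varepsilon$ in the $2b$ coordinates of the piece $(\beta,O)$. Since $\int\chi'=0$, the derivative $\partial_j\mathcal M_\varepsilon f$ is an integral, of total mass at most $3/\varepsilon$, of differences of $f$ at points that differ by at most $\varepsilon$ in coordinate $j$ only. By (9) and Theorem 4.3(3), $\mathbb E|\partial_j\mathcal M_\varepsilon f|\le C$.

Put $f_O(u)=(\mathcal M_\varepsilon f)(UO(u-z))$, which is defined on $z+[-\frac52\tau,\frac52\tau]^B$. By the chain rule, $O\nabla f_O=U^{\mathsf T}\kappa$ with $\mathbb E\|\kappa\|_1\le Cb$. Hence $\mathbb E\|O\nabla f_O\|_U\le Cb$.

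By Theorem 4.3(2) and (3), $\mathbb E|f_O-f_{\mathcal C}|\le CN\gamma$ pointwise. Fact 2.2 and $N\gamma/\eta_3=1/m$ give
$$\mathbb E\|O\nabla f_\beta(u)\|_U\le Cb+\sqrt{2b}\cdot Cb/m\le Cb .$$
Average over $O$ and apply Lemma 2.5. ∎

### 5.2 Gradients on Faces

For a face $\Gamma$ with free coordinates $S$, let $f_\Gamma=\mathcal M_{\eta_1}(\widehat f|_\Gamma)$, smoothed in those coordinates. In this subsection $x_0\in\Gamma\cap[-1,1]^m$ is within distance $2$ of a typical point. Up to a shift, every point of $X$ that enters our estimates has base point within distance $1$ of $x_0$, and is therefore good.

**Lemma 5.2.** *Let $\mathcal C$ be a chart on $\Gamma$ with shift $0$ and frame $G$. Let $w\in\mathbb R^S$ be a function of $f$ that always satisfies*
$$|w|\le m,\qquad|Gw|^2\le1/N,\qquad\|Gw\|_\infty\le\Lambda/N.\tag{12}$$
*Then $\mathbb E\langle\nabla f_\Gamma(x_0),w\rangle\le C$.*

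**Proof.** Let $f_\xi=\mathcal M_{\eta_2}(f_{\mathcal C}\circ\psi_\xi\circ G)$, and let $\bar f$ be the average of $f_\xi$ over $\xi\in\Xi$. Fix $x\in x_0+[-\eta_1,\eta_1]^S$, and write $B_\xi=B(Gx,\xi)$. The expected size of $B_\xi$ is at most $6N/L\le b/4$. By Fact 2.3, $|B_\xi|\le b$ for all but a negligible fraction of $\xi$.

Fix such a $\xi$. By (7), the map $\psi_\xi\circ G$ sends the cube $x+[-\eta_2,\eta_2]^S$ into the part $z+[-2\tau,2\tau]^B$ of a single block $\beta$, where $z=z(Gx,\xi)$ and $B\supseteq B_\xi$. The base points of this block are within $\delta$ of $x$. So (10) gives $\mathbb E|f_\xi(x)-\widehat f(x)|\le C\delta$, and consequently
$$\mathbb E|\bar f(x)-\widehat f(x)|\le C\delta.\tag{13}$$

By Lemma 5.1 and Fact 2.2,
$$\nabla f_\xi(x)=\mathcal M_{\eta_2}\nabla(f_\beta\circ\psi_\xi\circ G)(x)+e_\xi,\qquad\mathbb E\|e_\xi\|_1\le Chb\,\eta_3/\eta_2\le m^{-3}.$$
On this cube only the coordinates in $B_\xi$ move, each with slope at most $L$. Hence
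$$\langle\nabla f_\xi(x),w\rangle\le L\,|(Gw)_{B_\xi}|\cdot\mathcal M_{\eta_2}\big(|\nabla f_\beta|\circ\psi_\xi\circ G\big)(x)+m\|e_\xi\|_1.\tag{14}$$

Now fix $f$, and hence $w$, and let $\xi$ be random. The variables $(N/\Lambda)^2(Gw)_i^2\,1[i\in B_\xi]$ lie in $[0,1]$. Their expectations sum to at most $3N/(L\Lambda^2)\le b/(8\Lambda^2)$, and $b/(8\Lambda^2)\ge k_0$. By Fact 2.3, $|(Gw)_{B_\xi}|\le\sqrt b/N$ for all but a negligible fraction of $\xi$.

The exceptional $\xi$ of either kind contribute negligibly, because $|\nabla f_\xi|\le3h/\eta_2=m^{O(1)}$ always. For the others, insert the bound $\sqrt b/N$ in (14), and then average over $f$ and $\xi$ using Lemma 5.1. This gives
$$\mathbb E\langle\nabla\bar f(x),w\rangle\le CLb/N+o(1)\le C.$$

Finally, by (13) and Fact 2.2, the vectors $\nabla f_\Gamma(x_0)$ and $\mathcal M_{\eta_1}\nabla\bar f(x_0)$ differ by at most $Ch\delta/\eta_1\le Cm^{-9}$ in expected $\ell_1$ norm. ∎

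**Lemma 5.3.** *Let $\mathcal W=\{w\in\mathbb R^S:|w|\le\sqrt p,\ \|w\|_\infty\le\Lambda/\sqrt m\}$. Then*

1. *$\mathbb E|f_\Gamma(x_0)-\widehat f(x_0)|\le C\eta_1$;*
2. *$\mathbb E|\nabla f_\Gamma(x_0)|\le C/\sqrt m$;*
3. *$\mathbb E\max_{w\in\mathcal W}\langle\nabla f_\Gamma(x_0),w\rangle\le Cp/\sqrt m$.*

**Proof.** Part 1 follows from (10). For the other parts, call $t$ *flat* for $w$ if it satisfies the inequality in (F3).

For Part 2, let $w$ have length $\sqrt m/2$ and point along $\nabla f_\Gamma(x_0)$. Consider the Gaussian chart with index $t$. By (F1), $|Gw|^2\le(1+p)/(2N)$. If $t$ is flat for $w$, then $\|Gw\|_\infty\le\Lambda/(2N)$. So Lemma 5.2 applies to $w\cdot1[t\text{ is flat for }w]$. Average over $t$. Since the inner product is non-negative and at least half of the indices are flat, we get $\mathbb E\langle\nabla f_\Gamma(x_0),w\rangle\le C$.

For Part 3, let $w$ be $\sqrt m/(2p)$ times a maximizer, and use the coordinate chart with index $t$. The first $N$ entries of $Gw$ are at most $\Lambda/(2N)$ in absolute value, and their squares sum to at most $1/(4N)$. Since $|w|\le\frac12\sqrt{m/p}$, the squares of the last $N$ entries sum to at most $1/(2N)$. These entries are also at most $\Lambda/(2N)$ in absolute value when $t$ is flat. So (12) holds for flat $t$, and we conclude as before. ∎

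### 5.3 An Inequality for Shift-Invariant Functions

Let $k=\lfloor(\ln m)/20\rfloor$, and define a norm on $\mathbb R^m$ by
$$\|a\|_*=\max\{\langle a,w\rangle:|w|\le1,\ \|w\|_\infty\le\Lambda/\sqrt m\}.$$

**Lemma 5.4.** *Every shift-invariant $\varphi:\{-1,1\}^m\to[0,1]$ satisfies*
$$\operatorname{Var}(\varphi)\le2\pi\,\mathbb E_y\|\mathrm D\varphi(y)\|_*+8W^{>k}(\varphi).$$

**Proof.** Fix $t>0$. Put $\rho=e^{-t}$, $\lambda=\rho/\sqrt{1-\rho^2}$ and $Z=\mathrm DT_\rho\varphi=\rho\,T_\rho\mathrm D\varphi$. If $y'$ is $\rho$-correlated with $y$, then
$$Z_i(y)=\lambda\,\mathbb E_{y'}\Big[\varphi(y')\frac{y_i'-\rho y_i}{\sqrt{1-\rho^2}}\Big].$$
The fractions are orthonormal functions of $y'$, so Bessel's inequality gives $|Z(y)|\le\lambda$ for every $y$. By shift invariance, $\mathbb EZ_i^2=\mathbb E|Z|^2/m\le\lambda^2/m$ for every $i$.

Let $\theta=\lambda\Lambda/\sqrt m$ and $w_i=Z_i1[|Z_i|\le\theta]$. Then $w/\lambda$ is admissible in the definition of $\|\cdot\|_*$. By convexity of the norm,
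$$\mathbb E\langle Z,w\rangle\le\lambda\,\mathbb E\|Z\|_*\le\lambda\,\mathbb E\|\mathrm D\varphi\|_* .$$

Write $Z=Z^{\rm lo}+Z^{\rm hi}$, where the two parts come from the degrees at most $k$ and above $k$ of $\varphi$. One of $|Z_i^{\rm lo}|,|Z_i^{\rm hi}|$ is at least $|Z_i|/2$, so
$$Z_i^2\,1[|Z_i|>\theta]\le4(Z_i^{\rm hi})^2+16(Z_i^{\rm lo})^4/\theta^2 .$$
By Bonami's lemma, the expectations of the last terms sum to at most $16\cdot9^k\Lambda^{-2}\,\mathbb E|Z|^2\le\frac12\mathbb E|Z|^2$. Therefore
$$\mathbb E|Z|^2\le2\lambda\,\mathbb E\|\mathrm D\varphi\|_*+8\,\mathbb E|Z^{\rm hi}|^2 .$$
Integrate over $t>0$, using $2\int\mathbb E|Z|^2dt=\operatorname{Var}(\varphi)$, $2\int\mathbb E|Z^{\rm hi}|^2dt=W^{>k}(\varphi)$ and $\int\lambda\,dt=\pi/2$. ∎

### 5.4 From the Faces to the Hypercube

Generate $x\sim\mu^m$ from a uniform $y\in\{-1,1\}^m$ by replacing each coordinate, independently with probability $q$, by a uniform point of $(-1,1)$. Let $S(x)$ be the set of replaced coordinates. Put $\varphi(y)=\mathbb E_x[\widehat f(x)\mid y]$. This is a random shift-invariant function with values in $[0,1]$.

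**Lemma 5.5 (High Degrees).** $\mathbb E\big[\operatorname{Var}_{\mu^m}(\widehat f)-\operatorname{Var}(\varphi)+W^{>k}(\varphi)\big]\le C/\sqrt m$.

**Proof.** On a circle of length $4/q$, let $\Upsilon$ be the trapezoid wave that equals $1$ and $-1$ on two arcs of equal length, joined by two ramps of length $2$ and slopes $\pm1$. If $\vartheta$ is uniform on the circle, then $\Upsilon(\vartheta)\sim\mu$. Apply $\Upsilon$ coordinatewise to a uniform point $\vartheta$ of the $m$-fold product, and let $\omega\in\mathbb R^m$ be a standard Gaussian. We first show that
$$\mathbb E\big|\widehat f(\Upsilon(\vartheta+\omega))-\widehat f(\Upsilon(\vartheta))\big|\le C/\sqrt m.\tag{15}$$

Let $\tilde f=\mathcal M_{\eta_0}(\widehat f\circ\Upsilon)$. Except with negligible probability, $\Upsilon(\vartheta)$ is typical and at most $h$ coordinates of $\vartheta$ are within $\eta_0$ of a ramp. In that case $\Upsilon$ maps the $\eta_0$-cube around $\vartheta$ into one face, to points where Lemma 5.3 applies. By (10), Lemma 5.3(1), Lemma 5.3(2) and Fact 2.2,
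$$\mathbb E|\tilde f(\vartheta)-\widehat f(\Upsilon(\vartheta))|\le C\eta_0,\qquad\mathbb E|\nabla\tilde f(\vartheta)|\le C/\sqrt m+Cm\eta_1/\eta_0\le C/\sqrt m .$$
The exceptional $\vartheta$ do not affect these bounds, since $|\nabla\tilde f|\le3m/\eta_0$.

For each $s$, the point $\vartheta+s\omega$ is uniform and independent of $\omega$. So, as in the Maurey–Pisier argument [Pis],
$$\mathbb E|\tilde f(\vartheta+\omega)-\tilde f(\vartheta)|\le\int_0^1\mathbb E|\langle\nabla\tilde f(\vartheta+s\omega),\omega\rangle|\,ds\le\mathbb E|\nabla\tilde f(\vartheta)| .$$
This proves (15).

Next we compare two Markov operators on $L_2(\mu)$. Let $\mathsf P$ be the operator of the one-dimensional pair $(\Upsilon(\vartheta),\Upsilon(\vartheta+\omega))$. Let $\mathsf R$ be the operator of the pair $(x,x')$ generated independently, as above, from signs $y,y'$ of correlation $1-q$. Both are positive semidefinite contractions, and $\mathsf R$ has finite rank.

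For $u\in L_2(\mu)$ put $\mathcal E(u)=\mathbb E(u(s)-u(y))^2$, where $s$ is uniform in $(-1,1)$ and $y$ is an independent sign. From any point of a ramp, a Gaussian step reaches each of the two flat arcs with probability at least $\Pr[2\le\omega\le3]$. Hence $\langle u,(I-\mathsf P)u\rangle\ge cq\,\mathcal E(u)$.

Under $\mathsf R$, the points $x,x'$ differ only if one of them was replaced or the signs differ. This has probability $O(q)$. In each case the triangle inequality bounds the mean squared difference of $u$ by $4\mathcal E(u)$. Hence $\langle u,(I-\mathsf R)u\rangle\le Cq\,\mathcal E(u)$.

It follows that $0\preceq\mathsf P\preceq I-c(I-\mathsf R)$ for some $c\in(0,1)$. The order between positive semidefinite operators is preserved by tensor powers. For $a_i\in[0,1]$, convexity in $c$ gives $\prod_i(1-ca_i)\le1-c+c\prod_i(1-a_i)$. Applying this to the eigenvalues of $I-\mathsf R$, we obtain
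$$I-\mathsf P^{\otimes m}\succeq c\,(I-\mathsf R^{\otimes m}).$$

Since $0\le\widehat f\le1$, inequality (15) bounds $\mathbb E\langle\widehat f,(I-\mathsf P^{\otimes m})\widehat f\rangle$ by $C/\sqrt m$. On the other hand,
$$\langle\widehat f,(I-\mathsf R^{\otimes m})\widehat f\rangle=\operatorname{Var}_{\mu^m}(\widehat f)-\operatorname{Var}(\varphi)+\sum_{J\subseteq[m]}\big(1-(1-q)^{|J|}\big)\widehat\varphi(J)^2 .$$
The difference of the variances is non-negative. As $qk\ge c$, the sum is at least $cW^{>k}(\varphi)$. ∎

**Lemma 5.6 (Low Degrees).** $\mathbb E\,\mathbb E_y\|\mathrm D\varphi(y)\|_*\le C/\sqrt m$.

**Proof.** If $|S(x)|\le h$, choose a face $\Gamma(x)$ containing $x$, depending only on $S(x)$ and the coordinates outside it. Let $Z(x)$ be $\nabla f_{\Gamma(x)}(x)$ restricted to $S(x)$ and extended by zero. If $|S(x)|>h$, let $Z(x)=0$.

By the definition of $\varphi$,
$$\mathrm D_i\varphi(y)=\frac{1-q}q\,\mathbb E_x\Big[1[i\in S(x)]\,\frac{\widehat f(x^{i\to1})-\widehat f(x^{i\to-1})}2\ \Big|\ y\Big].$$
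When $x$ is typical, Lemma 5.3(1) lets us replace $\widehat f$ by $f_{\Gamma(x)}$ at an expected cost of $C\eta_1$. Atypical $x$ contribute negligibly. Given $i\in S(x)$, the coordinate $x_i$ is uniform in $(-1,1)$ and does not affect $\Gamma(x)$. So the fundamental theorem of calculus gives
$$\mathrm D\varphi(y)=\frac{1-q}q\,\mathbb E_x[Z(x)\mid y]+e(y),\qquad\mathbb E\|e\|_1\le Cm\eta_1/q .$$

Let $w=w(f,y)$ attain $\|\mathrm D\varphi(y)\|_*$. The set $S(x)$ is independent of $(f,y)$. Apply Fact 2.3 to the variables $(m/\Lambda^2)w_i^2\,1[i\in S(x)]$. Except with negligible probability, $|w_{S(x)}|^2\le4q\le p$, and then $w_{S(x)}\in\mathcal W$.

Since $|Z|\le3h/\eta_1$, the exceptional cases and the atypical $x$ contribute negligibly. Lemma 5.3(3), applied to each typical $x$, gives $\mathbb E\langle Z(x),w\rangle\le Cp/\sqrt m$. Multiplying by $1/q=8/p$ finishes the proof. ∎

**Proof of Theorem 2.1.** It remains to prove Property 3. Lemmas 5.4, 5.5 and 5.6 together give (11).

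For typical $x$, (10) gives $\mathbb E|\widehat f(x)-f(v(x))|\le C\delta$. The function $f(v(\cdot))$ is Boolean, so for independent $x,x'\sim\mu^m$ conditioned on being typical,
$$\mathbb E|f(v(x))-f(v(x'))|=\mathbb E\big(f(v(x))-f(v(x'))\big)^2\le2\,\mathbb E\operatorname{Var}_{\mu^m}(\widehat f)+C\delta\le C/\sqrt m .$$
The uniform distribution on $V$ is within $1/m$ of $\mu_0$, and copies of one center are at distance $\varepsilon$. So passing to the average over pairs of $V$ adds only $O(1/m)$. ∎

## Appendix A. Proofs of the Lemmas on Frames

**Proof of Lemma 2.4.** Take independent standard Gaussian vectors. Property (F1) holds with probability $1-o(1)$, by the standard bounds on Gaussian norms and sample covariance matrices.

For (F2), note that $\mathbb E[g\sin\langle g,a\rangle]=ae^{-|a|^2/2}$. For fixed $a$ and $t$, each coordinate of the sample mean is an average of $N\ge m^{11}$ independent variables of bounded subgaussian norm. It deviates by more than $m^{-4}$ with probability at most $2e^{-cm^3}$. Take a union bound over an $m^{-5}$-net of the ball of radius $e^m$, which has $e^{O(m^2)}$ points. Under (F1) the error is $O(m)$-Lipschitz in $a$, and (F2) follows.

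For (F3), fix a unit vector $w$. An index $t$ has $\max_j|\langle g_{t,j},w\rangle|>\Lambda/2$ with probability at most $2Ne^{-\Lambda^2/8}\le1/16$. More than half of the $m^2$ indices do so with probability at most $2^{-m^2}$. Take a union bound over a $(1/m)$-net of the sphere, of size at most $(3m)^m$, and use $|g_{t,j}|\le2\sqrt m$. ∎

**Proof of Lemma 2.5.** We use a volume argument of the kind in [Glu]. The unit ball of $\|\cdot\|_U$ is the absolute convex hull of the $2b$ rows of $U$, each of norm at most $1$. Every point of it lies in the absolute convex hull of $b$ of the rows. By Hadamard's inequality its volume is at most $\binom{2b}b2^b/b!$.

The Euclidean unit ball has volume at least $(2/\sqrt b)^b$. For a uniform unit vector $a$, polar coordinates therefore give $\mathbb E\|a\|_U^{-b}\le(4e/\sqrt b)^b$. By Jensen's inequality, $\mathbb E\|a\|_U\ge\sqrt b/(4e)$.

Thus the claim holds for a Haar-random orthogonal matrix. Round this matrix to a $\frac1{100}$-net $\mathcal O$ in the operator norm, of size $e^{O(b^2)}$. This changes $\|Oa\|_U$ by at most $\sqrt{2b}\,|a|/100$, which is less than half of the bound. ∎

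## Appendix B. Proof of Lemma 4.4 (Triangle Inequality for the Quotient)

**Centered vectors.** Let $o=\sigma v(y)$, where $\sigma\in\mathbb Z_m$ and $y\in\{-1,1\}^m$ are uniform. The law of $o$ is shift-invariant. Choose vectors $\mathbf v$ for $v\in X$ with $\|\mathbf v-\mathbf w\|^2=d(v,w)$, translated so that $\mathbb E\,\mathbf o=0$. Write $\sigma\mathbf v$ for the vector of $\sigma v$. With $o'$ an independent copy of $o$,
$$2\langle\mathbf v,\mathbf w\rangle=\mathbb E\,d(v,o)+\mathbb E\,d(w,o)-d(v,w)-\mathbb E\,d(o,o').$$
So inner products are shift-invariant. By the triangle inequality for $d$,
$$|\langle\mathbf u-\mathbf v,\mathbf w\rangle|\le d(u,v)\quad\text{for all }u,v,w.\tag{16}$$

We can write $Q_0=r^2+\text{const}-\mathcal K(r)$, where $0\le\mathcal K(r)\le Cp\,e^{-r^2/p}$. In particular, $\mathcal K(r)\le C/m$ for $r\ge1$. Any point of $\Omega$ has $r\ge1$ from a uniform vertex of the cube, except with negligible probability. If $v,w$ have base points $x,x'$, Theorem 4.3(1) therefore gives
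$$\langle\mathbf v,\mathbf w\rangle=\langle x,x'\rangle/m+\tfrac12\mathcal K(r(x,x'))+O(1/m).$$
Hence $\|\mathbf v\|=1+o(1)$ for all $v$. For good $v$ and $\sigma\ne0$ we have $r(x,\sigma x)\ge1$, and so $|\langle\mathbf v,\sigma\mathbf v\rangle|\le3m^{-2/5}$.

For good $w$, the Gram matrix of the vectors $(\sigma\mathbf w)^{\otimes3}$ thus has norm at most $1+o(1)+27m^{-1/5}$. Consequently, for every $v$,
$$\sum_\sigma\langle\mathbf v,\sigma\mathbf w\rangle^6\le1+o(1).\tag{17}$$

**The orbit sums.** For good $v$ let $\mathbf W_v=m^{-1/2}\sum_\sigma(\sigma\mathbf v)^{\otimes11}$. This vector depends only on the orbit of $v$, and
$$\langle\mathbf W_v,\mathbf W_w\rangle=\sum_\sigma\langle\mathbf v,\sigma\mathbf w\rangle^{11}.$$
Let $Q(v,w)=\|\mathbf W_v-\mathbf W_w\|^2$.

Let $u,v,w$ be good. Replace $u$ and $w$ by shifts so that $a=d(u,v)=d_*(u,v)$ and $a'=d(v,w)=d_*(v,w)$. By symmetry assume $a\le a'$. For $s,t\in[0,1]$ put
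$$\kappa_\sigma(s,t)=\big\langle(1-s)\mathbf v+s\mathbf u,\ (1-t)\sigma\mathbf v+t\,\sigma\mathbf w\big\rangle .$$
By (16),
$$|\partial_s\kappa_\sigma|\le a,\qquad|\partial_t\kappa_\sigma|\le a',\qquad|\partial_s\partial_t\kappa_\sigma|\le2a.$$
By (17) and convexity, $\sum_\sigma\kappa_\sigma^6\le C$. For $\sigma\ne0$ we have $|\kappa_\sigma|\le3m^{-2/5}+2a'$. Since $d$ is bounded, it follows that
$$\sum_\sigma|\kappa_\sigma|^9\le C,\qquad\sum_{\sigma\ne0}\kappa_\sigma^{10}\le C\big(m^{-8/5}+a'\big).$$
Now integrate the identity
$$\partial_s\partial_t(\kappa_\sigma^{11})=11\kappa_\sigma^{10}\,\partial_s\partial_t\kappa_\sigma+110\kappa_\sigma^9\,\partial_s\kappa_\sigma\,\partial_t\kappa_\sigma$$
over the unit square and sum over $\sigma$. We obtain
$$\langle\mathbf W_u-\mathbf W_v,\mathbf W_w-\mathbf W_v\rangle=11\langle\mathbf u-\mathbf v,\mathbf w-\mathbf v\rangle\iint\kappa_0^{10}+O\big(aa'+m^{-8/5}a\big).\tag{18}$$

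**Comparison with $d_*$.** Take $w=u$ in (18). Since $\kappa_0=1+o(1)+O(a)$, we get $Q(u,v)\le Ca$ always, and $Q(u,v)\ge a$ when $a$ is below a small constant $c_0$.

If $a\ge c_0$, then $\langle\mathbf u,\sigma\mathbf v\rangle\le1-c_0/2+o(1)$ for every $\sigma$. By (17), and because the exponent is odd,
$$\langle\mathbf W_u,\mathbf W_v\rangle\le(1-c_0/2)^5+o(1).$$
Also $\|\mathbf W_u\|=1+o(1)$, and likewise for $v$. So $Q(u,v)\ge c$. In all cases, $c\,d_*\le Q\le C\,d_*$.

**The triangle inequality.** The main term in (18) is non-negative, because $d$ is a metric. Writing $Q'=Q(u,v)$ and $Q''=Q(v,w)$, we conclude that for a constant $C_2$,
$$Q(u,w)\le Q'+Q''+C_2Q'Q''+C_2m^{-8/5}\min(Q',Q'').$$
The kernel $\tilde Q=\ln(1+C_2Q)$ is comparable to $Q$. Taking logarithms absorbs the product term, and for large $m$,
$$\tilde Q(u,w)\le\tilde Q(u,v)+\tilde Q(v,w)+\tfrac1m\min\big(\tilde Q(u,v),\tilde Q(v,w)\big).$$

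Finally let $\bar d=\tilde Q^{\,1-1/m}$, which is again a kernel. For $0<s\le t$, concavity gives
$$\big(t+(1+\tfrac1m)s\big)^{1-1/m}\le t^{1-1/m}+(1-m^{-2})\,s\,t^{-1/m}\le t^{1-1/m}+s^{1-1/m}.$$
So $\bar d$ satisfies the triangle inequality. For bounded $t\ge0$ we have $ct\le t^{1-1/m}\le et+e^{1-m}$, which gives the stated bounds. ∎
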